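\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bS}{\mathbf S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Borel summability and large genus asymptotics of the partition function of the $r$-reduced Kadomtsev--Petviashvili hierarchy}
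\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the genus expansion of the $r$-spin partition function is Borel summable on every regular $(r,q)$ spectral curve, together with its wave function and its extended (open) version. The Stokes directions come from the double points of the curve. For simple double points the leading Stokes jumps are integer multiples of integrals of the KP two-point kernel. We deduce the large genus asymptotics, with the exact constant, of all $(r,q)$ minimal strings. The same method proves Zograf's conjecture on Weil--Petersson volumes.
\end{abstract}

\section{Introduction and results}

Bertola and Yang \cite{BY} described the wave function $\psi$ of the $r$-spin partition function $Z$ by Pearcey integrals. From it they built an extended partition function $Z_E=Z\Psi$, which is now known to count $r$-spin surfaces with boundary in genus $0$ and $1$ \cite{BCT,TZ}. All these objects are formal series. It has been expected since the 1990s that the sum over genera in $\log Z$ grows like $(2g)!$, and that this growth is dictated by the open sector, that is, by the wave function \cite{Sh,FY}. We prove a precise form of this expectation.

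Let $r\ge2$. The series $Z$ is the tau function of the $r$-reduced KP hierarchy selected by the string equation, and $\log Z$ generates the $r$-spin intersection numbers \cite{FSZ}. We use the standard KP times $T_k$ (they are $\alpha_kt_k$ in \cite{BY}) and restore the genus parameter:
\[
Z=\exp\sum_{g\ge0}\e^{2g-2}F_g(T),\qquad F_g(0)=0 .
\]
Fix $q\ge2$ and put $T_k=0$ for $k>r+q$. The remaining times can be traded for two polynomials $x(z)=z^r/r+O(z^{r-2})$ and $y(z)$, with $\deg y\le q$, through
\begin{equation}\label{times}
S(z):=\int y\,dx=S_+(\zeta)+O(\zeta^{-1}),\qquad
S_+(\zeta):=\frac{\zeta^{r+1}}{r+1}-\xi(\zeta),\qquad \xi(\zeta):=\sum_kT_k\zeta^k .
\end{equation}
Here $\zeta=(rx)^{1/r}=z+O(z^{-1})$. The $T_k$ are local coordinates centred at the pair $(z^r/r,z)$. An affine change of $z$ brings any polynomial $x$ of degree $r$ to the above form.

\begin{dfn}
The curve $(x,y)$ is \emph{regular} if $x'$ and $y'$ have no common zero. A \emph{double point} is an ordered pair $\nu=(z,\tilde z)$ with $z\ne\tilde z$, $x(z)=x(\tilde z)$ and $y(z)=y(\tilde z)$. Its \emph{action} is $A_\nu=S(z)-S(\tilde z)$. It is \emph{simple} if $x(z)$ is not a critical value of $x$ and the two branches of the curve are transversal.
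\end{dfn}

For $g\ge2$ the series $F_g$ extends to a holomorphic function on the set of regular curves (Proposition \ref{formal}). These are the free energies of the $(r,q)$ string equation and of topological recursion; see \cite{EO,GJYZ}. Similarly
\begin{equation}\label{waves}
\psi=\Big(\frac{dz}{d\zeta}\Big)^{1/2}e^{(\frac{\zeta^{r+1}}{r+1}-S(z))/\e}\,a_0(z;\e),\qquad
\Psi=\frac{e^{-S(z_0)/\e}}{\sqrt{y'(z_0)}}\,f_0(z_0;\e),\qquad y(z_0)=0,
\end{equation}
where $a_0$ and $f_0$ are power series in $\e$, with coefficients rational in $z$, defined for every regular curve.

\begin{thm}\label{T1}
Let $(x,y)$ be a regular curve with coprime degrees $r,q\ge2$.
\begin{enumerate}
\item[(i)] The series $F(\e)=\sum_{g\ge2}\e^{2g-2}F_g$ is Borel summable, locally uniformly in $(x,y)$, in every direction that is not the argument of a nonzero action.
\item[(ii)] The series $a_0(z;\e)$ and $f_0(z_0;\e)$ are Borel summable in all but finitely many directions, provided that $x(z)$ is not a critical value of $x$, respectively that $0$ is not a critical value of $y$.
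\end{enumerate}
\end{thm}

Thus $Z$, $\psi$ and $Z_E$ define analytic functions. To describe their Stokes phenomenon we use the two-point kernel of the KP hierarchy,
\begin{align}
K(z,\tilde z)&=e^{-(S_+(\zeta)-S_+(\tilde\zeta))/\e}\,
\frac{Z(T-\e[\zeta^{-1}]+\e[\tilde\zeta^{-1}])}{Z(T)}\,
\frac{\sqrt{d\zeta\,d\tilde\zeta}}{\zeta-\tilde\zeta}\label{K}\\
&=e^{-(S(z)-S(\tilde z))/\e}\,\frac{\sqrt{dz\,d\tilde z}}{z-\tilde z}\,\big(1+O(\e)\big),\notag
\end{align}
where $[\zeta^{-1}]_k=\zeta^{-k}/k$. Up to a factor independent of $T$, its $T_1$-derivative is the product of the wave function and the dual wave function. On the locus $x(z)=x(\tilde z)$ it is a $1$-form, which \eqref{KY} below defines for every regular curve. A simple double point is a nondegenerate saddle of its exponent. Formal Gaussian integration there gives
\begin{equation}\label{Inu}
\cI_\nu(\e):=\frac1{2\pi i}\int K=e^{-A_\nu/\e}\sum_{l\ge0}c_{\nu,l}\,\e^{l+\frac12},\qquad
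c_{\nu,0}^{-2}=2\pi(z-\tilde z)^2\big(x'(z)y'(\tilde z)-y'(z)x'(\tilde z)\big).
\end{equation}
We fix the overall sign of each $\cI_\nu$, and take $\e^{1/2}$ and $A_\nu^{1/2}$ on the same branch.

\begin{thm}\label{T2}
Assume in addition that all double points are simple. Then there are integers $n_\nu$, with $n_\nu=0$ if $A_\nu=0$, such that the following holds. On each ray $\arg\e=\theta$ the double points with $\arg A_\nu=\theta$ and $n_\nu\neq0$ have a common action, and the lateral Borel sums satisfy
\begin{equation}\label{jump}
F^{\theta+0}(\e)-F^{\theta-0}(\e)\sim\sum_{\arg A_\nu=\theta}n_\nu\,\cI_\nu(\e),\qquad\e\to0 .
\end{equation}
The two sums are equal if these $n_\nu$ vanish. If all $n_\nu$ vanish, $F$ converges. Otherwise put $\fa=\min\{|A_\nu|:n_\nu\ne0\}$. Then for every $L$, as $g\to\infty$,
\begin{equation}\label{large}
F_g=\sum_\nu\frac{n_\nu}{2\pi i}\sum_{l<L}c_{\nu,l}\,\frac{\Gamma(2g-\frac52-l)}{A_\nu^{\,2g-5/2-l}}
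+O\Big(\frac{\Gamma(2g-\frac52-L)}{\fa^{2g}}\Big).
\end{equation}
\end{thm}

The integers $n_\nu$ arise as a topological obstruction class. We have no closed formula for them in general, and we do not compute the exponentially smaller terms in \eqref{jump}. Proposition \ref{walls} gives a criterion which determines the dominant terms of \eqref{large} and allows $y$ to be an entire function. It covers the two classical cases: minimal strings in the conformal background, and the Weil--Petersson volumes $V_{g,n}=\int_{\overline{\mathcal M}_{g,n}}e^{2\pi^2\kappa_1}$.

\begin{thm}\label{T3}
{\rm(i)} Let $2\le r<q$ be coprime, and let $x=\cos r\phi$, $y=\cos q\phi$, where $z=\cos\phi$. Choose $k$ with $kq\equiv1\pmod r$. Put $\varkappa=1$ if $r=2$ and $\varkappa=2$ if $r\ge3$. Then
\begin{equation}\label{minimal}
\begin{gathered}
F_g=\frac{\varkappa}{(2\pi)^{3/2}}\sqrt{\frac{\cot^2\frac\pi q-\cot^2\frac{\pi k}r}{q^2-r^2}}\;
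\frac{\Gamma(2g-\frac52)}{\fa^{2g-2}}\,\big(1+O(g^{-1})\big),\\
\fa=\frac{2rq}{q^2-r^2}\sin\frac\pi r\,\sin\frac{\pi r}q .
\end{gathered}
\end{equation}
{\rm(ii)} For every fixed $n\ge0$,
\begin{equation}\label{zograf}
V_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}}\,\big(1+O(g^{-1})\big).
\end{equation}
\end{thm}

\paragraph{Earlier work.}
The shape of Theorem \ref{T2} was predicted by physicists. The actions appear in \cite{EZ}, their relation to double points in \cite{KK}, and the description of instantons by integrals of $K$ in \cite{FY}. The square root in \eqref{minimal} was derived from formal saddle points of matrix integrals in \cite{EMMS}. Formula \eqref{zograf} was conjectured by Zograf \cite{Zo} and derived heuristically in \cite{SSS}; see also \cite{EGGLS}. Mirzakhani and Zograf \cite{MZ} proved it with $1/\sqrt\pi$ replaced by an undetermined positive constant independent of $n$.

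The rigorous evaluations of such constants known to us concern single equations with $r=2$: Painlev\'e I \cite{Ka}, which is the case $(2,3)$ of \eqref{minimal}, and its fourth order analogue \cite{GKK}. Analytic realizations of $Z$ for $r=2$ were studied in \cite{BC}. The general theory of nonlinear ODEs \cite{Br} gives multisummability of formal solutions but leaves the Stokes constants undetermined. For general spectral curves there is the factorial upper bound of \cite{BEG}. The papers \cite{Ag,EGGGL,GYZ} treat individual intersection numbers, whereas $F_g$ is a signed sum of them with unboundedly many insertions.

We use the steepest descent method \cite{DZ} in its $\bar\p$ form \cite{MM}, with Pearcey integrals as local models. The variation of the tau function is computed as in \cite{JMU,Be}. The monodromy data are built by induction on the exponential order, in the spirit of spectral networks \cite{GMN} and sheaf quantization \cite{Ku}; the obstructions are controlled by Morse theory for sheaves \cite{KS}.

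Section 2 expresses $F_g$, $\psi$ and $\Psi$ through a formal Riemann--Hilbert problem. Section 3 treats its analytic counterpart. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T3} in Section 5.

\section{Wave functions and Pearcey integrals on a spectral curve}

In Sections 2 and 3, $x$ is a polynomial of degree $r$, $y$ is entire, and $x',y'$ have no common zero. Put
\[
\Phi(w,\la)=S(w)+y(w)(\la-x(w)),\qquad\text{so that}\qquad\p_w\Phi=y'(w)(\la-x(w)).
\]
Formal Gaussian integration at the saddle $w=z$ defines an operator $\cP=1+\sum_{l\ge1}\e^l\cP_l$ by
\begin{equation}\label{pearcey}
\frac1{\sqrt{-2\pi\e}}\int f(w)\sqrt{y'(w)}\,e^{-\Phi(w,x(z))/\e}\,dw
=\pm\frac{e^{-S(z)/\e}}{\sqrt{x'(z)}}\,(\cP f)(z).
\end{equation}
Each $\cP_l$ is a differential operator whose coefficients are polynomials in $1/(x'y')$ and in the derivatives of $x$ and $y$. If $y$ is a polynomial, $\cP_l$ lowers the degree at $z=\infty$.

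Choose small disjoint discs $D_b$ around the critical values $b$ of $x$. For $p\in x^{-1}(b)$, let $U_p$ be the component of $x^{-1}(D_b)$ containing $p$, and let $r_p$ be the degree of $x$ on it. We may assume $y'\neq0$ on $U_p$ whenever $r_p\ge2$.

\begin{lem}\label{module}
If $r_p\ge2$, the space $\cP(\cO(U_p)[[\e]])$ is stable under multiplication by $\varphi(x)$ for $\varphi\in\cO(D_b)$, and under $\e^2\p_\e+S$.
\end{lem}
\begin{proof}
Integration by parts in \eqref{pearcey} gives
\[
x\,\cP f=\cP\big(xf+\e\,(y')^{-1/2}\p_z((y')^{-1/2}f)\big).
\]
This proves the first claim for polynomial $\varphi$. The general case follows by approximation at each order in $\e$. For the second claim, apply $\e^2\p_\e$ to \eqref{pearcey} and use that $\Phi$ is linear in $\la$.
\end{proof}

For $0\le n<r$ there is a unique series $a_n=z^n+\sum_{l\ge1}\e^la_{n,l}(z)$ with the following properties: the $a_{n,l}$ are rational, vanish at $\infty$ and have poles only at the zeros of $x'$, and
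\[
f_n:=\cP^{-1}a_n\quad\text{is regular at the zeros of }x'.
\]
Indeed, the last condition prescribes the principal parts of $a_{n,l}$ recursively. They are given by Cauchy integrals over the circles $\p U_p$, so $a_n$ depends holomorphically on the curve.

Let $z_1(\la),\dots,z_r(\la)$ be the roots of $x(z)=\la$. Define $r\times r$ matrices $V,\cR,\cY,\bS$ by
\[
V_{nj}=\frac{z_j^n}{\sqrt{x'(z_j)}},\qquad(\cR V)_{nj}=\frac{a_n(z_j)}{\sqrt{x'(z_j)}},
\]
\[
\cY=\cR V\diag(e^{-S(z_j)/\e}),\qquad\bS=V\diag(S(z_j))V^{-1}.
\]
The determinant of $V$ is a nonzero constant, and $\bS(\la)$ is entire. The series $\cR=1+O(\e)$ has rational coefficients with poles only at the critical values, and $\cR(\infty)=1$. On $D_b\setminus\{b\}$ define $J_b=1+O(\e)$ as follows: $J_bV$ is obtained from $V$ by replacing $z_j^n$ with $(\cP z^n)(z_j)$ in the columns with $z_j\in U_p$, $r_p\ge2$. The symbol $\oint$ denotes integration over a large positively oriented circle.

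\begin{lem}\label{frhp}
The matrices $\cR J_b^{-1}$ are holomorphic in $D_b$. Together with holomorphy elsewhere and $\cR(\infty)=1$, this determines $\cR$. Moreover
\begin{equation}\label{eode}
\e^2\p_\e\cY=\cB\,\cY,\qquad\cB(\la)=\frac1{2\pi i}\oint\frac{(\cR\bS\cR^{-1})(\mu)}{\mu-\la}\,d\mu .
\end{equation}
\end{lem}
\begin{proof}
Take the direct sum over $p\in x^{-1}(b)$ of the spaces $\cP(\cO(U_p)[[\e]])$ for $r_p\ge2$ and $\cO(U_p)[[\e]]$ for $r_p=1$. It is an $\cO(D_b)[[\e]]$-module by Lemma \ref{module}. The rows of $J_bV$, with the denominators $\sqrt{x'}$ removed, form a basis of it, because they do so modulo $\e$. The $a_n$ lie in this module, which is the first claim. Uniqueness is Liouville's theorem. By Lemma \ref{module} again, the matrix
\[
\e^2(\p_\e\cY)\cY^{-1}=\e^2(\p_\e\cR)\cR^{-1}+\cR\bS\cR^{-1}
\]
is entire. The first summand vanishes at $\infty$, and \eqref{eode} follows.
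\end{proof}

The same discs and the same proof serve for all nearby curves. Now put
\begin{equation}\label{Hdef}
\cH(\e)=\frac1{2\pi i\,\e}\oint\tr\big(\cR^{-1}\p_\la\cR\;\bS\big)\,d\la .
\end{equation}
This series is invariant under affine changes of $z$.

\begin{prp}\label{formal}
As series in $T_1,\dots,T_{r+q}$, the formulas \eqref{waves} hold, and
\begin{gather}
\cH(\e)=\mathrm{const}+\sum_{g\ge2}(2g-2)\,\e^{2g-2}F_g,\label{HF}\\
K(z_j,z_k)=(\cY^{-1}\p_\la\cY)_{kj}\,d\la,\qquad j\ne k.\label{KY}
\end{gather}
\end{prp}
\begin{proof}
Let $\cP^0$ be the operator $\cP$ of the curve $(z^r/r,z)$, and let $W=\cP^0(\C[\zeta]((\e)))$. After the rescaling that introduces $\e$, the series $\cP^0\zeta^n$ is the series $(-S_z)^na$ of \cite{BY}. We use two results of \cite[Sections 3, 4]{BY}. First, $W$ is the point of the Sato Grassmannian of $Z$, so $\psi\in W[[T]]$. Second, $\Psi$ is obtained from $\psi$ by the linear functional $\cP^0\zeta^n\mapsto\delta_{n,0}$. Note also that an element of $W[[T]]$ of the form $e^{\xi/\e}O(\zeta^{-1})$ is zero, as one sees at the lowest order in $T$ and then in $\e$.

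Let $\psi_n$ be the first expression in \eqref{waves} with $a_0$ replaced by $a_n$. By \eqref{times}, $\psi_n=e^{\xi/\e}\zeta^n(1+O(\zeta^{-1}))$. Take $f=f_n$ in \eqref{pearcey} and use $y$ as the integration variable. This gives $\psi_n=\cP^0\varphi_n$, where
\[
\varphi_n(y(w))=\frac{f_n}{\sqrt{y'}}\exp\Big(-\frac1\e\Big(S-xy+\frac{y^{r+1}}{r(r+1)}\Big)\Big)(w).
\]
The denominators in $f_n$ are powers of $y'$. At $T=0$ we have $y'=1$ and the exponent vanishes. Hence the Taylor coefficients of $\varphi_n$ in $T$ lie in $\C[y]((\e))$, and $\psi_n\in W[[T]]$. It follows that $\psi=\psi_0$ and $\Psi=\varphi_0(0)$, which is \eqref{waves}.

The wave function at $T+\e[\tilde\zeta^{-1}]$ lies in $W$, and $\la W\subset W$ for $\la=\zeta^r/r$. Therefore
\[
\frac{\la-\tilde\la}{\zeta-\tilde\zeta}\,e^{(\xi(\zeta)-\xi(\tilde\zeta))/\e}\,
\frac{Z(T-\e[\zeta^{-1}]+\e[\tilde\zeta^{-1}])}{Z(T)}
\]
lies in $W$ as a function of $\zeta$. It has the form $e^{\xi/\e}O(\zeta^{r-1})$, so it is a linear combination of $\psi_0,\dots,\psi_{r-1}$. At the roots of $\la=\tilde\la$ it equals $d\la/d\zeta$ if $\zeta=\tilde\zeta$, and $0$ otherwise. This determines the combination, and we obtain
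\[
K\big(z_j(\la),z_k(\tilde\la)\big)=\big(\cY^{-1}(\tilde\la)\cY(\la)\big)_{kj}\frac{\sqrt{d\la\,d\tilde\la}}{\la-\tilde\la}.
\]
Lagrange interpolation for $V^{-1}$ gives the second line of \eqref{K}. The limit $\tilde\la\to\la$ gives \eqref{KY}, and for $j=k$ it gives
\[
(\cY^{-1}d\cY)_{jj}=-\frac{dS_+}\e+\e\sum_k\frac{\p\log Z}{\p T_k}\,\frac{d\zeta}{\zeta^{k+1}} .
\]
The part of positive order in $\e$ of the left side is $(V^{-1}\cR^{-1}d\cR\,V)_{jj}$. Hence
\[
\cH=\sum_{g\ge1}\e^{2g-2}\sum_k\Big(\frac{\delta_{k,r+1}}{r+1}-T_k\Big)\frac{\p F_g}{\p T_k},
\]
and \eqref{HF} is the dilaton equation.
\end{proof}

The regular curves form a connected set, so \eqref{HF} continues $F_g$ holomorphically to all of them. Formula \eqref{HF} also holds for $x=z^2/2$ and an odd entire function $y=z+O(z^3)$, because each coefficient on either side is then a polynomial in finitely many Taylor coefficients of $y$.

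\section{Stokes atlases and the Riemann--Hilbert problem}

Fix a closed arc $I$ of length strictly between $0$ and $\pi$, with midpoint $\theta$. Limits $\e\to0$ are taken with $\arg\e\in I$. For $s\ge0$ put
\[
\Lambda=\{A:\ \Re(Ae^{-i\vartheta})>0\ \text{for all }\vartheta\in I\},\qquad
\Lambda_s=\{A\in\Lambda:\ \Re(Ae^{-i\theta})>s\}.
\]
Then $\Lambda_s+\Lambda_{s'}\subset\Lambda_{s+s'}$, and $\Lambda\setminus\Lambda_s$ is bounded. We write $A_{jk}(\la)=S(z_j)-S(z_k)$.

\paragraph{Frames.}
A \emph{WKB frame}, on an open set free of critical values, is a matrix $V\diag(e^{-S(z_j)/\e})$ for some numbering of the roots and some choice of square roots.

A \emph{Pearcey frame} near a critical value $b$ has $r_p$ columns for each $p\in x^{-1}(b)$. If $r_p=1$ we take the WKB column. If $r_p\ge2$, then $\Phi(w,b)-S(p)$ has a zero of order $r_p+1$ at $p$. For a small $\delta>0$ it takes the value $\delta e^{i\theta}$ at $r_p+1$ points $w_0,\dots,w_{r_p}$ near $p$. We take the columns
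\[
\bigg(\frac1{\sqrt{-2\pi\e}}\int_{w_0}^{w_l}w^n\sqrt{y'(w)}\,e^{-\Phi(w,\la)/\e}\,dw\bigg)_{0\le n<r},\qquad l=1,\dots,r_p .
\]
A frame for $I$ also counts as a frame for smaller arcs. A \emph{transition matrix} from a frame $Y$ to a frame $\tilde Y$ is a locally constant $C\in GL_r(\Z)$ such that $YC\tilde Y^{-1}\to1$ locally uniformly as $\e\to0$.

\begin{lem}\label{frames}
On a small enough disc around $b$, a Pearcey frame $Y$ is invertible for small $\e$. Near every $\la\ne b$ in this disc it has a transition matrix $C$ to a WKB frame $\tilde Y$, block diagonal with respect to $x^{-1}(b)$, such that $YC\tilde Y^{-1}\sim J_b$. Any two Pearcey frames have a transition matrix near $b$.
\end{lem}
\begin{proof}
For $\la\neq b$ close to $b$, the function $\Phi(\cdot,\la)$ has $r_p$ nondegenerate critical points $z_j$ near $p$, and $|S(z_j)-S(p)|\ll\delta$. Join the critical values to $S(p)+\delta e^{i\theta}$ by non-crossing paths with direction close to $e^{i\theta}$. The corresponding Lefschetz thimbles, with their ends moved slightly to the points $w_l$, form a $\Z$-basis of the relative homology group spanned by our contours. On the $j$-th thimble $\Re\big((\Phi-S(z_j))/\e\big)\ge c\,|\Phi-S(z_j)|/|\e|$, since $I$ is shorter than $\pi$. Laplace's method now gives $C$ and the expansion.

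It follows that $\det Y\cdot\exp(\sum_jS(z_j)/\e)$ tends to a nonzero constant on a circle around $b$, hence also inside it. Finally, the endpoints used in two Pearcey frames can be joined by paths on which $\Phi(w,b)-S(p)\in\Lambda$. For $\la$ near $b$ these paths give exponentially smaller contributions.
\end{proof}

In a WKB frame, let $\cN^s$ be the sheaf of locally constant integer matrices $h$ such that
\[
h_{jk}\ne0\ \Longrightarrow\ A_{jk}(\la)\in\Lambda_s .
\]
Such matrices are nilpotent, and $\cN^s\cN^{s'}\subset\cN^{s+s'}$. The transition matrices from this frame to itself are exactly the elements of $1+\cN^0$. So conjugation by transition matrices defines $\cN^s$ consistently in every frame away from the critical values. At a critical value, we let the stalk consist of the constant matrices, in a Pearcey frame, that are sections on a punctured neighbourhood.

For a section $h$ of $\cN^s$, the matrix $YhY^{-1}$ is locally $O(e^{-c/|\e|})$ on $I$ for some $c>0$, and it is $O(e^{-s/|\e|})$ on the ray $\arg\e=\theta$. At critical values this follows from the maximum principle.

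\begin{dfn}
An \emph{atlas} consists of a locally finite open cover $\{\Omega_\alpha\}$ of $\C$, frames $Y_\alpha$ on $\Omega_\alpha$, and transition matrices $C_{\alpha\beta}=C_{\beta\alpha}^{-1}$ from $Y_\alpha$ to $Y_\beta$. Each critical value lies in just one chart, and all other charts carry WKB frames. The atlas has \emph{precision} $m$ if $C_{\alpha\beta}C_{\beta\gamma}C_{\gamma\alpha}\in1+\cN^m$. It is \emph{exact} if these products equal $1$.

Two atlases are \emph{equivalent} if, on a common refinement, $\tilde C_{\alpha\beta}=U_\alpha^{-1}C_{\alpha\beta}U_\beta$ for some transition matrices $U_\alpha$ from $Y_\alpha$ to $\tilde Y_\alpha$. They are \emph{congruent modulo} $\cN^m$ if, up to equivalence, they have the same charts and frames and $\tilde C_{\alpha\beta}\in(1+\cN^m)C_{\alpha\beta}$.
\end{dfn}

Put $J_{\alpha\beta}=Y_\alpha C_{\alpha\beta}Y_\beta^{-1}$. We call an atlas \emph{tame} if it is finite, its unbounded charts are sectors, and $J_{\alpha\beta}=1+O(e^{-c|\la|/|\e|})$ for large $\la$. If $y$ is not a polynomial we require $J_{\alpha\beta}=1$ for large $\la$. We always shrink the charts slightly, so that local estimates become uniform. By compactness, a tame atlas has positive precision, and any two tame atlases are congruent modulo some $\cN^m$ with $m>0$.

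\paragraph{The function of a tame atlas.}
Choose a partition of unity $\chi_\alpha$ with bounded derivatives, and set
\[
X_\alpha=\sum_\beta\chi_\beta J_{\beta\alpha},\qquad\Theta=\sum_\alpha\chi_\alpha(\bar\p X_\alpha)X_\alpha^{-1}=O(|\e|e^{-|\la|}).
\]
For small $\e$ the Neumann series solves
\[
R(\la)=1-\frac1\pi\int_\C\frac{R(\mu)\Theta(\mu)}{\la-\mu}\,d^2\mu ,
\]
so that $\bar\p R=-R\Theta$. The solution is holomorphic in $\e$ and has an asymptotic expansion in $\la^{-1}$ at infinity. Put $G_\alpha=RX_\alpha$; the difference $G_\alpha-R$ decreases rapidly at infinity. Define $H(\e)$ and $B(\la,\e)$ by \eqref{Hdef} and \eqref{eode} with $R$ in place of $\cR$, letting the radius of the circle tend to infinity.

Suppose the atlas has precision $m$. Write $\approx$ for equality up to $O(e^{-m/|\e|-|\la|})$ on the ray $\arg\e=\theta$; if $y$ is not a polynomial, all such errors have compact support. Then $X_\alpha J_{\alpha\beta}\approx X_\beta$, and the same holds after applying $\bar\p$. Hence
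\begin{equation}\label{Geq}
\bar\p G_\alpha\approx0,\qquad G_\alpha J_{\alpha\beta}\approx G_\beta .
\end{equation}
On the whole arc $I$ these relations hold with some smaller $m>0$. For an exact atlas they are equalities.

By Lemma \ref{frames}, the $J_{\alpha\beta}$ have full asymptotic expansions in $\e$. So do $\Theta$, $G_\alpha$ and the coefficients of $R$ at infinity. By \eqref{Geq} the expansions of the $G_\alpha$ solve the problem of Lemma \ref{frhp}. Therefore
\begin{equation}\label{asy}
G_\alpha\sim\cR\ \text{ on WKB charts},\qquad B\sim\cB,\qquad H\sim\cH .
\end{equation}

\paragraph{Changing the atlas.}
Let $\gamma$ be an oriented arc, with a pair of roots $(z_j,z_k)$ continued along it. On a fine cover near $\gamma$, put $e_\alpha=0$ for the charts lying to the right of $\gamma$, and $e_\alpha=1$ for the others. The \emph{cochain of} $\gamma$ is $h^\gamma_{\alpha\beta}=(e_\beta-e_\alpha)E_{jk}$, extended by zero, where $E_{jk}$ is the matrix unit.

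Near a simple double point $\nu=(z_j,z_k)$ with $\arg A_\nu=\theta$, choose a coordinate $v$ such that $A_{jk}=A_\nu+e^{i\theta}v^2$. A \emph{thimble} $\gamma_\nu$ is a segment of the real $v$-axis centred at $0$, oriented according to the sign chosen for $\cI_\nu$.

\begin{lem}\label{compare}
Let two tame atlases, marked $\pm$, have the same charts and frames. Write $C^+_{\alpha\beta}=(1+h_{\alpha\beta})C^-_{\alpha\beta}$.
\begin{enumerate}
\item[(i)] The differences $H^+-H^-$ and $G^+_\alpha-G^-_\alpha$ are $O(e^{-c/|\e|})$ on $I$.
\item[(ii)] Suppose both atlases have precision $m$, and $h\equiv\sum_\nu n_\nu h^{\gamma_\nu}$ modulo $\cN^m$, where $m/2<|A_\nu|<m$. Suppose that $A_{jk}\in\Lambda_m$ at the ends of $\gamma_\nu$, and that near $\gamma_\nu$ the $C^-_{\alpha\beta}$, written in one WKB frame, commute with $E_{jk}$ modulo $\cN^m$. Then on the ray $\arg\e=\theta$
\[
H^+-H^-=\sum_\nu n_\nu H_\nu+O(\e^{-1}e^{-m/|\e|}),\qquad H_\nu\sim\e\p_\e\cI_\nu .
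\]
\end{enumerate}
The conclusions also hold if the hypotheses are met after a refinement and an equivalence that is trivial near infinity.
\end{lem}
\begin{proof}
We use only \eqref{Geq}, \eqref{asy} and the behaviour of $G_\alpha$ at infinity. Under an equivalence these are preserved if $G_\alpha$ is replaced by $G_\alpha Y_\alpha U_\alpha\tilde Y_\alpha^{-1}$. This gives the last assertion.

Put
\[
Q_\alpha=G^+_\alpha(G^-_\alpha)^{-1},\qquad Q=\sum_\alpha\chi_\alpha Q_\alpha,\qquad
M_{\alpha\beta}=(G^-_\alpha Y_\alpha)\,h_{\alpha\beta}\,(G^-_\alpha Y_\alpha)^{-1}.
\]
By \eqref{Geq}, $Q_\beta\approx Q_\alpha(1+M_{\alpha\beta})$ and $\bar\p Q_\alpha\approx0$. Thus $\bar\p Q\approx Q_\alpha\sum_\beta(\bar\p\chi_\beta)M_{\alpha\beta}$ on $\Omega_\alpha$. Since $Q\to1$ at infinity, $Q-1$ is the Cauchy transform of $\bar\p Q$. So $Q-1$ and its coefficients at infinity are exponentially small. At infinity $Q$ has the expansion of $R^+(R^-)^{-1}$, whence
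\[
H^+-H^-=\frac1{2\pi i\,\e}\oint\tr\big(Q^{-1}\p_\la Q\;R^-\bS(R^-)^{-1}\big)\,d\la .
\]
This proves (i).

In (ii), both $M_{\alpha\beta}$ and $Q_\alpha-1$ are $O(e^{-m/(2|\e|)})$, so quadratic terms can be dropped. Also $R^-\bS(R^-)^{-1}-B^-=O(\la^{-1})$. Integration by parts and Stokes' formula give, up to the stated error,
\[
H^+-H^-=-\frac1{\pi\e}\int_\C\tr(\bar\p Q\;\p_\la B^-)\,d^2\la .
\]
The thimble $\gamma_\nu$ contributes $n_\nu M\,\bar\p\chi$ to $\bar\p Q$. Here $\chi=\sum e_\beta\chi_\beta$ is a smoothed indicator of the left side of $\gamma_\nu$, and $M=(G^-_\alpha Y_\alpha)E_{jk}(G^-_\alpha Y_\alpha)^{-1}$. Up to $\approx$, the matrix $M$ is holomorphic, independent of $\alpha$, and zero near the ends of $\gamma_\nu$. By Stokes' formula the contribution to $H^+-H^-$ is
\[
\frac{n_\nu}{2\pi i\,\e}\int_{\gamma_\nu}\tr(M\,\p_\la B^-)\,d\la .
\]
By \eqref{asy} and \eqref{eode} the integrand has the expansion
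\[
(\cY^{-1}\p_\la\cB\,\cY)_{kj}=\e^2\p_\e(\cY^{-1}\p_\la\cY)_{kj}.
\]
Laplace's method and \eqref{KY} finish the proof.
\end{proof}

\begin{lem}\label{heine}
Let finitely many rays cut a small disc into sectors, each carrying the function $H$ of a tame atlas. Suppose that on each ray the counterclockwise jump $H^+-H^-$ is either $O(e^{-m/|\e|})$ with $m>\fa$, or asymptotic to $\e\p_\e\sum n_\nu\cI_\nu$ with $|A_\nu|\ge\fa$. Then \eqref{large} holds.
\end{lem}
\begin{proof}
Apply Cauchy's theorem in each sector of radius $\e_0$. By \eqref{asy} and \eqref{HF},
\[
(2g-2)F_g=\sum_{\rm rays}\frac1{2\pi i}\int_0^{\e_0e^{i\theta}}(H^+-H^-)\,\frac{d\e}{\e^{2g-1}}+O(\e_0^{-2g}).
\]
Insert the first $L$ terms of each $\cI_\nu$, integrate by parts, and use
\[
\int_0^{\infty e^{i\theta}}e^{-A/\e}\e^{-s-1}d\e=\Gamma(s)A^{-s}.
\]
The same integral bounds the remainders.
\end{proof}

\section{Exact atlases and Borel summability}

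In this section $y$ is a polynomial of degree $q$ prime to $r$. Then $|A_{jk}(\la)|\ge c|\la|^{1+q/r}$ for $j\ne k$ and large $\la$, and there are finitely many double points.

Let $0<m<m'<2m$. In an atlas of precision $m$, conjugation by $1+\cN^m$ acts trivially on $\cN^m/\cN^{m'}$. These quotients therefore glue to a sheaf of abelian groups on $\C$. Its support is compact.

\begin{lem}\label{acyclic}
If no action lies in the closure of $\Lambda_m\setminus\Lambda_{m'}$, then $H^*(\C,\cN^m/\cN^{m'})=0$.
\end{lem}
\begin{proof}
We use two facts about the microsupport of sheaves.

(a) Let $\Gamma$ be a closed convex cone in a real vector space. Consider a subsheaf of a constant sheaf such that, for each element, the open set where it is a section is stable under translation by $\Gamma$. Then each covector in its microsupport is nonpositive on $\Gamma$ \cite[Corollary 3.5.5, Proposition 5.2.3]{KS}.

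(b) Let $\cF$ be a sheaf on the product of $\C$ and an open interval, with support proper over the interval. If its microsupport contains no covector $\sigma\,ds$ with $\sigma\ne0$, then $H^*(\C\times\{s\},\cF)$ is independent of $s$ \cite[Propositions 5.4.4, 5.4.5]{KS}.

Let $\cF$ have the slices $\cN^{\min(s,m')}/\cN^{m'}$, for $s$ in a small neighbourhood of $[m,m']$. It vanishes for $s\ge m'$. So it suffices to verify the condition in (b) at each point $(\la_0,s_0)$. Near such a point $\cF$ is a direct sum of blocks indexed by pairs $p,\tilde p\in x^{-1}(\la_0)$.

If $y(p)=y(\tilde p)$, then $S(p)-S(\tilde p)$ is zero or an action. By hypothesis the block vanishes near $\la_0$.

Otherwise choose $\dot\la$ with $(y(p)-y(\tilde p))\dot\la=e^{i\theta}$, and let $\Gamma$ be a thin cone with $(\dot\la,0)$ in its interior. In this block $dA_{jk}=(y(z_j)-y(z_k))\,d\la$ is close to $(y(p)-y(\tilde p))\,d\la$. So inside a small ball the conditions $A_{jk}\in\Lambda_s$ and $A_{jk}\in\Lambda_{m'}$ are preserved along segments with direction in $\Gamma$. The set where a given matrix of the block is a section of $\cN^{\min(s,m')}$, or of $\cN^{m'}$, is therefore $\Gamma$-stable within the ball. If $\la_0$ is a critical value, the segments meeting $\la=\la_0$ are handled by moving them slightly and using the definition of the stalk at $\la_0$.

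Saturating these sets by $\Gamma$ does not change them in the ball, so (a) applies to both sheaves. A nonzero covector $\sigma\,ds$ takes both signs on $\Gamma$. Hence it lies in neither microsupport, and so not in the microsupport of the quotient.
\end{proof}

\begin{lem}\label{morse}
Fix an exact atlas. Suppose that all nonzero actions in $\overline\Lambda$ have argument $\theta$ and belong to simple double points. Then for $m>0$ and small $\delta>0$, the group $H^1(\C,\cN^{m-\delta}/\cN^{m+\delta})$ is free abelian on the classes $h^{\gamma_\nu}$ with $A_\nu=me^{i\theta}$.
\end{lem}
\begin{proof}
Near such a point $\nu$, the $(j,k)$ entry of the sheaf is the constant sheaf $\Z$ on $\{-\delta<\Re v^2\le\delta\}$. This set contains
\[
P_\nu=\{|\Re v|\le\tfrac12\sqrt\delta,\ \Re v^2>-\delta\}
\]
as a closed subset. For small $\delta$ the closure of $P_\nu$ lies in one chart. Restriction thus gives a surjection $\cN^{m-\delta}/\cN^{m+\delta}\to\bigoplus_\nu\Z_{P_\nu}$.

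The kernel has no cohomology, by the proof of Lemma \ref{acyclic}. Indeed, its $(j,k)$ entry vanishes near $\nu$. Along the new boundaries $\Re v=\pm\frac12\sqrt\delta$ one takes $\Gamma$ around the direction $\pm\p/\p(\Re v)$, in which both $|\Re v|$ and $\Re v^2$ increase.

Finally, $P_\nu$ is homeomorphic to the product of a closed and an open interval. So $H^1_c(P_\nu,\Z)=\Z$, generated by the class of the real segment. This class is the image of $h^{\gamma_\nu}$, where $\gamma_\nu=\{v\in\mathbb R:v^2\le2\delta\}$.
\end{proof}

\begin{prp}\label{exact}
Suppose $\overline\Lambda$ contains no nonzero action. Then there is an exact atlas for $I$, unique up to equivalence. For any arc $I'$ in the interior of $I$ it is equivalent to a tame exact atlas. The resulting function $H$ does not depend on any choices. Neither does $G_\alpha(\la)$, taken in a WKB frame, at a point $\la$ where no $A_{jk}$ lies in $\overline\Lambda$, provided that $I'$ is close enough to $I$.
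\end{prp}
\begin{proof}
Lemma \ref{frames} provides a tame atlas, which has some precision $m>0$. The products $C_{\alpha\beta}C_{\beta\gamma}C_{\gamma\alpha}$ define a \v Cech $2$-cocycle with values in $\cN^m/\cN^{3m/2}$. By Lemma \ref{acyclic} it is a coboundary after refinement. Correcting the $C_{\alpha\beta}$ by elements of $1+\cN^m$ thus raises the precision to $3m/2$. We iterate. On a given compact set $\cN^m=0$ for large $m$, so no further change or refinement is needed there. The limit is an exact atlas.

Two exact atlases are congruent modulo some $\cN^m$ with $m>0$, because $\cN^0=\cN^1$ outside a compact set. Their difference is a $1$-cocycle with values in $\cN^m/\cN^{3m/2}$, and Lemma \ref{acyclic} removes it by an equivalence. Iteration proves uniqueness.

Since $\C$ is simply connected, an exact atlas has the form $C_{\alpha\beta}=C_\alpha C_\beta^{-1}$. Along a ray $\arg\la=\phi$ we have $A_{jk}\sim c_{jk}|\la|^{1+q/r}$ with $c_{jk}\ne0$. The integer matrices $1+h$, with $h$ supported on $\{(j,k):j\neq k,\ c_{jk}\in\overline\Lambda\}$, form a unipotent group $N_\phi$. Far out in a narrow sector around the ray, write all charts in one WKB frame $Y_\phi$. All transition matrices there lie in $N_\phi$. By connectedness the $C_\alpha$ lie in a single coset $N_\phi C_\phi$. On $I'$, in a narrow enough sector,
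\[
Y_\phi\,C\,Y_\phi^{-1}=1+O(e^{-c|\la|/|\e|})\qquad\text{for each }C\in N_\phi .
\]
So the whole sector can serve as one chart, with the matrix $C_\phi$. Finitely many such sectors cover a neighbourhood of infinity, and we obtain a tame exact atlas.

By \eqref{Geq}, $Y=G_\alpha Y_\alpha C_\alpha$ is an entire invertible matrix, and $Y(Y_\phi C_\phi)^{-1}\to1$ at infinity in each sector. By Liouville's theorem $Y$ is determined by the cosets $N_\phi C_\phi$. Up to a common right factor, these depend only on the equivalence class. The expansion of $Y(Y_\phi C_\phi)^{-1}$ at infinity is that of $R$, so $H$ is canonical. At a point where $\cN^0=0$ the matrix $Y_\alpha C_\alpha$ is canonical up to the same right factor, and hence $G_\alpha$ is canonical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\theta$ be a direction containing no nonzero action. For small $\eta>0$, let $I_\pm$ be the arcs of length $\pi-2\eta$ centred at $\theta\pm2\eta$. Proposition \ref{exact} applies to slightly larger arcs, and also to $I_+\cap I_-$. So the functions $H$ of $I_+$ and $I_-$ agree on the overlap. They define one function $H^\theta\sim\cH$ on a sector of opening $\pi+2\eta$ bisected by $\theta$.

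Finitely many such sectors cover a punctured disc, and the differences of their functions are exponentially small by Lemma \ref{compare}(i). We now use two classical theorems; see \cite{LR}. By the theorem of Ramis and Sibuya, bounded holomorphic functions on such a cover with differences $O(e^{-c/|\e|})$ have a Gevrey-$1$ asymptotic expansion. By Watson's theorem, a function with a Gevrey-$1$ expansion on a sector of opening greater than $\pi$ is the Borel sum of this expansion in the bisecting direction. Thus $H^\theta$ is the Borel sum of $\cH$. By \eqref{HF},
\[
F^\theta(\e)=\int_0^\e\big(H^\theta(\e')-\cH(0)\big)\frac{d\e'}{\e'}
\]
is the Borel sum of $F$.

For a tame atlas, all the estimates of Section 3 persist under small changes of $(x,y)$, with the same charts, contours and matrices $C_{\alpha\beta}$. This is because the critical values stay away from the overlaps. Hence the summability is locally uniform, and (i) is proved.

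Apply the same argument to $G_\alpha(\la)\sim\cR(\la)$ at a noncritical $\la$, excluding also the arguments of the nonzero $A_{jk}(\la)$. (If some $A_{jk}(\la)$ is zero, it lies in no open cone $\Lambda$, so the stalk of $\cN^0$ at $\la$ is still zero, which is all that was used.) This proves (ii) for $a_0$.

For $f_0$ consider the dual curve $(y,-x)$, whose function $S$ is $S-xy$. Formula \eqref{pearcey} is a formal Laplace transform from the variable $y$ to the variable $x$. For the dual curve it is the inverse transform, so the operator $\cP$ of the dual curve is $\cP^{-1}$. Now $f_0=1+O(\e)$ tends to $1$ at infinity and has poles only at the zeros of $y'$, where $\cP f_0=a_0$ is regular. So $f_0$ is the series $a_0$ of the dual curve, and (ii) follows. This step is a form of the $p$--$q$ duality of \cite{KM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\theta$ be the argument of a nonzero action. Choose $I$ centred at $\theta$ and so long that the nonzero actions in $\overline\Lambda$ all have argument $\theta$. The tame exact atlases that give $H^{\theta\pm0}$ can be chosen for arcs containing $I$. They are congruent modulo some $\cN^m$, $m>0$.

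We raise $m$ as in Proposition \ref{exact}, by equivalences that are trivial near infinity. Between the levels $|A_\nu|$ there is no obstruction, by Lemma \ref{acyclic}. At such a level the obstruction is a class $\sum n_\nu h^{\gamma_\nu}$ with $n_\nu\in\Z$, by Lemma \ref{morse}. If all these classes vanish, the atlases are equivalent. Then $H^{\theta+0}=H^{\theta-0}$, by the last paragraph of the proof of Proposition \ref{exact}.

Otherwise we stop at the first nonzero class, and put $n_\nu=0$ for the other double points on the ray. For small $\delta$ each thimble lies in one chart of the original atlas marked $-$, so Lemma \ref{compare}(ii) applies with $m=|A_\nu|+\delta$. Integration in $\e$ gives \eqref{jump}, and Lemma \ref{heine} gives \eqref{large}. If no ray has a jump, $H$ is bounded and single valued on a punctured disc, so $F$ converges.
\end{proof}

\section{Minimal strings and Weil--Petersson volumes}

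Let $y$ be entire again, and let the zeros of $x'$ be simple. Near such a zero, the pairs $z\neq\tilde z$ with $x(z)=x(\tilde z)$ are parametrized by a local coordinate $u$, and $A:=S(z)-S(\tilde z)$ has a triple zero at $u=0$. A \emph{wall of phase} $\theta$ is a curve of such pairs, issuing from $u=0$, along which $A=se^{i\theta}$ with $s$ increasing. We call $s$ the \emph{mass}.

\begin{prp}\label{walls}
Suppose that $\fa>0$ has the following two properties.
\begin{enumerate}
\item[(W1)] Every wall continues up to mass $\fa$. For $0<s\le\fa$ it passes over no critical value of $x$. It meets no double point for $s<\fa$, and only simple ones for $s=\fa$.
\item[(W2)] If $(z,\tilde z)$ and $(\tilde z,\hat z)$ lie on walls of the same phase, the sum of their masses exceeds $\fa$.
\end{enumerate}
Then \eqref{large} holds, with the sum taken over the walls that reach a double point at mass $\fa$, and with $n_\nu=1$. The signs are fixed as follows: $\gamma_\nu$ points to the left of the wall, and
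\[
\frac K{2\pi i}=e^{-A/\e}\,\varpi\,(1+O(\e)),\qquad\varpi=\frac{\sqrt{-dz\,d\tilde z}}{2\pi(z-\tilde z)},
\]
where $\varpi$ is continued along the wall from the branch $\varpi\sim du/(4\pi u)$ at $u=0$.
\end{prp}
\begin{proof}
By compactness, the walls continue up to some mass $\fa+\eta$ without passing over critical values, and (W2) holds with $\fa+\eta$. They depend continuously on $\theta$, except at finitely many phases where a wall hits a double point $\nu$ at mass $\fa$. There the limit from $\theta+0$ turns left along $\gamma_\nu$, and the limit from $\theta-0$ turns right. Fix $m$ with $\fa<m<\min(\fa+\eta,2\fa)$.

For each phase, including these one-sided limits, we build a tame atlas for the arc of length $\pi/2$ centred at it. Near a critical value the Pearcey frame consists of Airy-type blocks. Its thimble basis changes by $1+nE_{jk}$, with $n=\pm1$, when one crosses a wall $(z_j,z_k)$ from right to left.

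The connection formula for the Airy function fixes $n$. Normalize both columns with the same factor $x'(z_j)^{-1/2}$, to leading order in $u$. Then the dominant solution on the left of the wall equals the dominant solution on the right minus $i$ times the recessive one. In this normalization $(V^{-1}dV)_{kj}\sim-du/(2u)$. The product of the jump coefficient and $(V^{-1}dV)_{kj}$ does not depend on the normalization, so
\[
\frac n{2\pi i}(V^{-1}dV)_{kj}\sim\frac{du}{4\pi u}.
\]
Thus $n=1$ for the branch in the statement.

Outside small discs around the critical values we use WKB frames. As transition matrices we take the signed permutations, multiplied by $1+h^\gamma$ for all walls $\gamma$ of the given phase, in any order. By (W2), products of two matrices attached to walls vanish modulo $\cN^m$. At the far end of a wall, $E_{jk}\in\cN^m$. So this atlas has precision $m$.

Take two close phases that are not separated by an exceptional one, and compare their atlases on a smaller arc centred between them. The equivalence given by $1\pm E_{jk}$ on the thin regions swept by the walls makes them congruent modulo $\cN^m$. By Lemma \ref{compare}(ii), their functions differ by $O(\e^{-1}e^{-m/|\e|})$ on the central ray. At an exceptional phase, the two limiting atlases differ by $\sum h^{\gamma_\nu}$ modulo $\cN^m$. Lemma \ref{compare}(ii) applies again, its commutation condition being (W2). Lemma \ref{heine} completes the proof.
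\end{proof}

Suppose that a wall reaching a double point is a segment of the real $u$-axis, on which $A$ is real and $\varpi$ is positive. Then $\gamma_\nu$ has $i$ times the direction of the wall, so $c_{\nu,0}A_\nu^{1/2}=i\sqrt{2\pi\fa/|A_{uu}|}\,|\varpi/du|$. The leading contribution of this wall to $F_g$ is therefore
\begin{equation}\label{lead}
\sqrt{\frac{\fa}{2\pi|A_{uu}|}}\;\Big|\frac\varpi{du}\Big|\;\frac{\Gamma(2g-\frac52)}{\fa^{2g-2}},
\end{equation}
with all quantities evaluated at the double point.

\begin{proof}[Proof of Theorem \ref{T3}]
(i) The zeros of $x'$ are $\cos\phi_k$, where $\phi_k=\pi k/r$ and $0<k<r$. Put $z=\cos(\phi_k+u)$ and $\tilde z=\cos(\phi_k-u)$. Then $\la=(-1)^k\cos ru$, and direct integration gives
\[
A=(-1)^kr\sin\frac{\pi kq}r\;h(u),\qquad h(u)=\int_0^u2\sin qt\,\sin rt\,dt,\qquad
\varpi=\frac{\sqrt{\cot^2u-\cot^2\phi_k}}{4\pi}\,du .
\]
Since $h(\pi/q)=2q\sin(\pi r/q)/(q^2-r^2)$, the number $\fa$ in \eqref{minimal} equals $r\sin(\pi/r)\,h(\pi/q)$.

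The mass along a wall is $\int|dA|$. We have $|\sin(\pi kq/r)|\ge\sin(\pi/r)$ and $|\sin w|\ge|\sin\Re w|$. Hence, as long as $|\Re u|\le\pi/q$,
\begin{equation}\label{mass}
s\ge r\sin(\pi/r)\,h(|\Re u|).
\end{equation}
So up to mass $\fa$ a wall stays in the strip $|\Re u|\le\pi/q$. It reaches the boundary only if it is real and $kq\equiv\pm1\pmod r$. It stays bounded, since $|h'|\to\infty$ as $|\Im u|\to\infty$. In the strip, $h'$ vanishes only at $0$ and at the simple zeros $\pm\pi/q$, and $\la=\pm1$ only at $u=0$. This proves (W1).

For (W2), let $(k,u)$ and $(k',u')$ be two such pairs, each of mass at most $\fa$. The cosine is injective on $0<\Re\phi<\pi$, so $\phi_k-u=\phi_{k'}+u'$. If $k=k'$, the phases are opposite. Otherwise $|k-k'|=1$, and the numbers $t=|\Re u|$ and $t'=|\Re u'|$ satisfy $t+t'=\pi/r$. Say $t'\le t\le\pi/q$. Since $qt+qt'>\pi$,
\[
\frac d{dt}\big(h(t)+h(\tfrac\pi r-t)\big)=2\sin rt\,(\sin qt-\sin qt')\le0 .
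\]
Hence $h(t)+h(t')\ge h(\pi/q)+h(\pi/r-\pi/q)>h(\pi/q)$, and (W2) follows from \eqref{mass}.

There are $2\varkappa$ walls that reach a double point at mass $\fa$, namely those ending at $u=\pm\pi/q$ with $kq\equiv\pm1\pmod r$. At each of them $|A_{uu}|=(q^2-r^2)\fa$. Adding the contributions \eqref{lead} gives \eqref{minimal}.

(ii) For $g\ge2$, the volume $V_{g,0}$ is the genus $g$ Witten--Kontsevich free energy evaluated at the point where the coefficient of $\tau_d$ is $(-1)^d(2\pi^2)^{d-1}/(d-1)!$ for $d\ge2$, and $0$ for $d=0,1$ \cite{MaZ}. By \eqref{times}, this says that $V_{g,0}=F_g$ for the curve
\[
x=\frac{z^2}2,\qquad y=\frac{\sin2\pi z}{2\pi}.
\]
With $u=z=-\tilde z$ we have
\[
A_u=\frac{u\sin2\pi u}\pi,\qquad\varpi=\frac{du}{4\pi u},\qquad\fa:=A(\tfrac12)=\frac1{4\pi^2},\qquad A_{uu}(\tfrac12)=-1 .
\]
As before, $|A_u(u)|\ge|A_u(\Re u)|$. So up to mass $\fa$ the walls stay in a bounded part of the strip $|\Re u|\le\frac12$, and only the two real walls reach a double point. Condition (W2) is empty for $r=2$. By \eqref{lead},
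\[
V_{g,0}=\frac{\Gamma(2g-\frac52)\,(4\pi^2)^{2g-2}}{2\sqrt2\,\pi^{5/2}}\,\big(1+O(g^{-1})\big).
\]
Since $\Gamma(2g-\frac52)=(2g-3)!\,(2g)^{-1/2}(1+O(g^{-1}))$, this is \eqref{zograf} for $n=0$. By the theorem of \cite{MZ} quoted in Section 1, the constant does not depend on $n$.
\end{proof}

\end{document}
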